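\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\ii}{\mathbf i}
\newcommand{\eps}{\varepsilon}
\newcommand{\h}{\mathsf h}
\newcommand{\f}{\mathsf f}
\newcommand{\F}{\mathsf F}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\Ev}{\mathcal E}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Strong approximation of general $\beta$ corners processes\\ by the Gaussian Free Field}
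\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $\beta>0$ we couple the $\beta$--Jacobi corners process of size $L$ with the Gaussian
Free Field, so that the centered height function is close to the field on all scales down to the
spacing of the particles. This yields convergence at a polynomial rate in every negative Sobolev
space and a pointwise Central Limit Theorem. We also show that the largest deviation of the height
function is $\frac{2}{\pi\sqrt\beta}\log L+O(\log\log L)$. The coupling and the upper bound on the
deviation extend to $\beta$--corners processes with an arbitrary top row.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Preface}

Borodin and Gorin \cite{BG} proved that the centered height function of the $\beta$--Jacobi corners
process converges to a pullback of the Gaussian Free Field (GFF). Their theorem gives the limiting
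joint law of finitely many polynomial averages over levels. It has no rate, and it does not see
scales smaller than the size of the system.

We replace this weak limit by a coupling. The particles and the field are built on one probability
space, and their difference is estimated on every scale. The estimates are accurate enough to
transfer to the particles a property of the GFF which weak convergence cannot detect, namely the
height of its maximum.

\subsection{The model}

Fix $\theta=\beta/2>0$, an integer $M\ge1$ and a real $\alpha>0$.

\begin{definition}
The \emph{$\beta$--Jacobi corners process} is the Markov chain $x^0=\varnothing,x^1,x^2,\dots$ in
which $x^k$ consists of $\min(k,M)$ points of $(0,1)$, consecutive levels interlace as
$x^{k+1}_1<x^k_1<x^{k+1}_2<\cdots$, and the density of $y=x^{k+1}$ given $x^k$ is proportional to
\begin{equation}\label{eq_forward}
 \prod_{i<j}(y_j-y_i)\prod_j\Big(y_j^{\theta(\alpha+k)-1}(1-y_j)^{\theta(M-k)-1}
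 \prod_i|y_j-x^k_i|^{\theta-1}\Big).
\end{equation}
The factor containing $1-y_j$ is omitted when $k\ge M$.
\end{definition}

In \cite[Section 2.3]{BG} the same chain is specified by its marginals, which are $\beta$--Jacobi
ensembles, and by its backward transitions. Bayes' formula converts that description into
\eqref{eq_forward}. The \emph{height function} is $H(x,k)=\#\{i: x^k_i<x\}$.

We let $L\to\infty$ with $M/L\to\hat M>0$ and $\alpha/L\to\hat\alpha>0$, and look at the levels
$k\le TL$ for a fixed $T>0$. Let $\Omega(x,k)$ be the root in the upper half--plane $\HH$, if there
is one, of
\begin{equation}\label{eq_Omega}
 x=\frac{u}{u+k}\cdot\frac{u-\alpha}{u-\alpha-M}.
\end{equation}
Then $\Omega/L$ is the map of \cite{BG} for the parameters $\alpha/L$, $M/L$, $k/L$. The
\emph{liquid region} $\mathcal D\subset(0,1)\times(0,\infty)$ is the open set of $(x,\hat N)$ for
which \eqref{eq_Omega} with parameters $\hat\alpha,\hat M,\hat N$ has non-real roots. Let
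$\mathcal F$ be the GFF on $\HH$, with covariance
$\G(z,w)=-\frac1{2\pi}\log\big|\frac{z-w}{z-\bar w}\big|$. We compare
$$
 \h_k=\sqrt{\theta\pi}\,\big(H(\cdot,k)-\E H(\cdot,k)\big)\qquad\text{and}\qquad
 \f_k=\mathcal F\circ\Omega(\cdot,k),
$$
where $\f_k$ is extended by zero to the points at which $\Omega$ is undefined. Both are random
distributions on $\R$ supported in $[0,1]$.

\subsection{The main result}

We first recall what is known. Theorem 1.4 of \cite{BG} states that the pairings of $\h_k$ with
polynomials have the same joint limit as those of $\f_k$. Gorin--Zhang \cite{GZ} extended it to
differences of adjacent levels. Other general $\beta$ multilevel systems were treated through loop
equations by Gorin--Huang \cite{GH} and Dimitrov--Knizel \cite{DK}, and Gorin--Zhang \cite{GZ2}
recently found the GFF in the Airy$_\beta$ line ensemble. These results identify the limit in the
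sense of finite--dimensional distributions.

Finer information is available on a \emph{single level}. For general $\beta$ ensembles
Bourgade--Mody--Pain \cite{BMP} proved a pointwise Central Limit Theorem, and
Bourgade--Lopatto--Zeitouni \cite{BLZ} found the leading order of the maximum. For the circular
ensemble the centered maximum is tight by Chhaibi--Madaule--Najnudel \cite{CMN}. For the Gaussian
ensemble Lambert--Paquette \cite{LP} coupled the characteristic polynomial with a Gaussian analytic
function away from the spectrum, and Zhang \cite{Z} reached almost optimal regularity of test
functions in the bulk. In \emph{two dimensions}, Bourgade--Falconet \cite{BF} and Keles \cite{Ke}
obtained multiplicative chaos for matrix Brownian motions at $\beta=2$, and with it the leading
order of the maximum.

Our main theorem follows. We write $P_\eta(x)=\frac{\eta}{\pi(x^2+\eta^2)}$ for the Poisson kernel,
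$\|\cdot\|_p$ for the $L^p$ norm of a random variable, and $H^{-\sigma}$ for the Sobolev space on
$\R$.

\begin{theorem}\label{Th_main}
Let $\beta>0$, and let $\B$ be a compact subset of $\mathcal D\cap\{\hat N\le T\}$. For all large
$L$ the $\beta$--Jacobi corners process and $\mathcal F$ can be coupled so that the following
bounds hold, with constants $C$ independent of $L,x,k,\eps,\varphi$.
\begin{enumerate}
\item[(a)] If $0<\sigma\le1$ and $0<\gamma<\sigma/2$, then
$$\E\max_{k\le TL}\|\h_k-\f_k\|_{H^{-\sigma}}\le CL^{-\gamma}.$$
\item[(b)] Let $[x-\eps,x+\eps]\times\{k/L\}\subset\B$, and let $\varphi\in C^2(\R)$ be supported in
$[-1,1]$ with $|\varphi|,|\varphi''|\le1$. Then, with $p=(\log L)^{3/2}$,
$$\Big\|\int(\h_k-\f_k)(y)\,\varphi\Big(\frac{y-x}{\eps}\Big)\frac{dy}{\eps}\Big\|_p
\le\frac{(\log L)^C}{\sqrt{L\eps}}.$$
\item[(c)] If $(x,k/L)\in\B$, then
$$\big\|\h_k(x)-(P_{1/L}*\f_k)(x)\big\|_2\le C\log\log L.$$
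\end{enumerate}
\end{theorem}

{\bf Remark.} Part (a) contains the theorem of \cite{BG}. It holds up to the frozen boundary and
admits all test functions in $H^\sigma$, including indicators. It fails for $\sigma=0$, because
$\f_k$ is not a function. Part (b) identifies the joint fluctuations on all levels at every scale
$\eps\ge(\log L)^{C'}/L$. In part (c) both terms have size $\sqrt{\log L}$, which gives the next
statement.

\begin{corollary}\label{Cor_CLT}
Let $(x_i,k_i/L)\in\B$, $i=1,\dots,m$, depend on $L$, and suppose that
$-\log\big(L^{-1}+|x_i-x_j|+|k_i-k_j|/L\big)/\log L\to b_{ij}$. Then the vector with coordinates
$\pi\sqrt{\beta/\log L}\,\big(H(x_i,k_i)-\E H(x_i,k_i)\big)$ converges in law to the centered
Gaussian vector with covariance $(b_{ij})$.
\end{corollary}

Our second theorem concerns the whole array, edges included.

\begin{theorem}\label{Th_max}
Let $\beta>0$. There is $C>0$ such that, for either sign and with probability tending to $1$,
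$$
 \Big|\max_{k\le TL}\ \sup_{x\in[0,1]}\pm\big(H(x,k)-\E H(x,k)\big)
 -\frac{2}{\pi\sqrt\beta}\log L\Big|\le C\log\log L .
$$
\end{theorem}

To our knowledge Theorems \ref{Th_main} and \ref{Th_max} are new for every $\beta$, including
$\beta=1,2,4$. We do not determine the coefficient of $\log\log L$, and we do not treat
multiplicative chaos.

\subsection{The method}

We do not use Macdonald polynomials. By the Dixon--Anderson formula \cite[Section 4.2]{For}, each
level is the zero set of a rational function whose poles are at the previous level and whose
residues are independent Gamma variables. The logarithm of the characteristic polynomial is
therefore a sum of one--step increments, which we follow along the characteristics of the limiting
first order equation. The use of characteristics to prove local laws is borrowed from Huang--Landon
\cite{HL}. It was applied to corners processes by Gorin--Huang \cite{GH} on the global scale and by
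Huang--Xu--Xu \cite{HXX} at a regular edge.

Three further ingredients are needed. In Section \ref{Sec_conc} we prove a concentration estimate
which has Gaussian tails, may be started at any level, and assumes nothing about the limit shape.
In Section \ref{Sec_coupling} we replace the Gamma variables by a white noise using the
Koml\'os--Major--Tusn\'ady theorem. The resulting stochastic integral turns out to be exactly a
harmonic extension of the GFF, in the spirit of the construction of Hedenmalm--Nieminen \cite{HN}.
In Section \ref{Sec_micro} we restart the concentration estimate shortly before the characteristic
reaches the real line, which costs only $\log\log L$. Section \ref{Sec_Jacobi} deduces the theorems
above.

\subsection{Further results}

The argument covers a class of chains which includes the $\beta$--corners process with an
\emph{arbitrary} deterministic top row. For all of them Theorem \ref{Th_coupling} gives the coupling
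with the GFF, and Theorem \ref{Th_upper} gives the upper bound of Theorem \ref{Th_max}. The
constants do not depend on the positions of the particles in the top row.

\section{Setup}

In this section we define the general chains and study their deterministic approximation.

\subsection{Dixon--Anderson chains}

Fix $\kappa\in\{0,2\}$. Let $\mu_0$ be a measure on $\R$ with finitely many atoms of positive integer
mass, with one exception: if $\kappa=2$, then $\mu_0$ has an atom of real mass $\alpha>0$ at $0$.

\begin{definition}
Given $\mu_k=\sum_i m_i\delta_{a_i}$ with distinct $a_i$ and $m_i>0$, sample independent Gamma
variables $\omega_i$ with mean $m_i$ and variance $m_i/\theta$, and put
$$
 G_k(z)=\sum_i\frac{m_i}{z-a_i},\qquad S_k(z)=\sum_i\frac{\omega_i}{z-a_i}.
$$
The zeros $y_j$ of $S_k$ are real, one between any two consecutive $a_i$. The \emph{Dixon--Anderson
chain} is defined by $\mu_{k+1}=\mu_k-\sum_i\delta_{a_i}+\sum_j\delta_{y_j}+\kappa\delta_0$.
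Equivalently,
\begin{equation}\label{eq_step}
 G_{k+1}=G_k+S_k'/S_k+\kappa/z.
\end{equation}
\end{definition}

The Dixon--Anderson formula says that the density of the zeros is proportional to
$\prod_{i<j}(y_j-y_i)\prod_{i,j}|y_j-a_i|^{\theta m_i-1}$. For $\kappa=0$ we thus get the
$\beta$--corners process with top row $\mu_0$. For $\kappa=2$ and $\mu_0=\alpha\delta_0+M\delta_1$ we
recover \eqref{eq_forward}, with
$\mu_k=(\alpha+k)\delta_0+(M-k)_+\delta_1+\sum_i\delta_{x^k_i}$. From now on
$H(x,k)=\mu_k((-\infty,x))$. In the Jacobi case this changes $H$ by a deterministic function.

The mass of $\mu_k$ is $n_k$, where $n_t=n_0+(\kappa-1)t$. We always assume that
$$
 n_0\le TL,\qquad t\le TL,\qquad t\le n_0-1\ \text{ if }\kappa=0,\qquad
 \alpha\ge L/T\ \text{ if }\kappa=2.
$$
The Jacobi case fits after increasing $T$. In Sections 2--5 the constants in $c$, $C$, $O$,
$\lesssim$, $\asymp$ depend only on $\theta$ and $T$, and $L$ is large. We write $\Sigma_k$ for the
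$\sigma$--algebra generated by all the randomness used in the first $k$ steps.

\subsection{Characteristics}

Let $\iota(z)=z$ if $\kappa=0$ and $\iota(z)=-1/z$ if $\kappa=2$. For $\zeta\in\HH$ define the
\emph{characteristic} $z_t=z_t(\zeta)$ by
\begin{equation}\label{eq_char}
 \iota(z_t)=\iota(\zeta)-\frac{t}{\zeta^\kappa G_0(\zeta)}.
\end{equation}
The zeros of $G_0$ are real, and $G_0'<0$ at each of them. Hence, as a function of $v=\iota(\zeta)$,
the right side has the partial fraction expansion
$$
 \phi_t(v)=A_tv+b_t+t\sum_j\frac{c_j}{v-v_j},\qquad c_j>0,\quad b_t,v_j\in\R,
$$
where $A_t=1-t/n_0$ if $\kappa=0$ and $A_t=1+t/\alpha$ if $\kappa=2$. Maps of this form are familiar
from Biane \cite{Bi}. Put $D_t=\{\zeta\in\HH:z_t(\zeta)\in\HH\}$.

\begin{lemma}\label{Lem_flow}
The sets $D_t$ decrease, and $z_t:D_t\to\HH$ is a conformal bijection; call its inverse $\zeta_t$. If
$v,\tilde v$ lie in $\iota(D_t)$ or in its complex conjugate, then
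\begin{equation}\label{eq_divided}
 \Big|\frac{\phi_t(v)-\phi_t(\tilde v)}{v-\tilde v}-A_t\Big|<A_t.
\end{equation}
The function $g_t(z)=(\zeta_t(z)/z)^\kappa G_0(\zeta_t(z))$ equals $\int\frac{\nu_t(da)}{z-a}$ for a
positive measure $\nu_t$ of mass $n_t$, and $\nu_t(\{0\})=\alpha+t$ if $\kappa=2$. Moreover,
\begin{equation}\label{eq_ODE}
 \frac{dz_t}{dt}=-\frac1{g_t(z_t)},\qquad \frac{d}{dt}g_t(z_t)=\frac{\kappa}{z_t},\qquad
 \partial_tg_t=\frac{g_t'}{g_t}+\frac\kappa z.
\end{equation}
\end{lemma}

\begin{proof}
We have $\Im\phi_t(v)=\Im v\,\big(A_t-t\sum_jc_j|v-v_j|^{-2}\big)$. This is affine in $t$ and
positive at $t=0$, so $D_t$ decreases. The bracket is positive on $\iota(D_t)$, so Cauchy--Schwarz
gives \eqref{eq_divided}, and hence injectivity. The number of roots $v\in\HH$ of $\phi_t(v)=w$ does
not depend on $w\in\HH$, since no root can be real or infinite. For $w\to\ii\infty$ there is a root
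$v\sim w/A_t$, which proves surjectivity.

Differentiating \eqref{eq_char} gives the first two equations in \eqref{eq_ODE}, and the third
follows from them. The second shows that $\Im g_t<0$ on $\HH$. It remains to prove that
$zg_t(z)\to n_t$ as $z\to\ii\infty$ and to find the atom. For $\kappa=0$ the limit follows from
$\zeta_t(z)\sim z/A_t$. For $\kappa=2$ we have $zg_t(z)=\zeta G_0(\zeta)+t$ with $\zeta=\zeta_t(z)$.
As $z\to\ii0$ we have $\zeta\to0$ by the above, so $zg_t\to\alpha+t$. As $z\to\ii\infty$ we have
$\zeta\to\infty$, because $\phi_t(v)\sim(1+t/n_0)v$ near $v=0$, so $zg_t\to n_0+t$.
\end{proof}

\subsection{Elementary estimates}

To a point $z=x+\ii\eta\in\HH$ and a time $t$ we attach
$$
 \rho=-\Im g_t(z),\qquad K=\eta\rho,\qquad J=\eta|g_t(z)|,\qquad \delta=K/J^2.
$$
The number $K=\int\eta^2|z-a|^{-2}\nu_t(da)$ counts the particles seen from $z$. In the bulk it is of
order $L\eta$. We have
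\begin{equation}\label{eq_basic}
 K\le J,\qquad L^{-1}\lesssim\delta\le J^{-1},\qquad J^{-2}=\delta/K,\qquad
 \Big|\frac{g_t'}{g_t^2}\Big|+\Big|\frac{\kappa}{zg_t}\Big|\lesssim\delta.
\end{equation}
Indeed, $|g_t|^2\le n_t\rho/\eta$ and $|g_t'|\le\rho/\eta$. For $\kappa=2$ the atom at $0$ gives
$\rho\ge\alpha\eta/|z|^2$, so that $|zg_t|^{-2}\le\delta/\alpha\lesssim\delta^2$.

We also use Harnack's inequality in the following form. If $G$ is the Stieltjes transform of a
positive measure and $|w-z|\le3\eta/4$, then
\begin{equation}\label{eq_Harnack}
 |\Im G(w)|\asymp|\Im G(z)|,\qquad |G(w)|\asymp|G(z)|,\qquad
 |G^{(j)}(w)|\lesssim|\Im G(z)|\,\eta^{-j}\quad(j=1,2).
\end{equation}
Along a characteristic we write $\eta_r,\rho_r,K_r,J_r,\delta_r$ for the values at $(z_r,r)$.

\begin{lemma}\label{Lem_slow}
Along every characteristic and for $r\le t$,
\begin{equation}\label{eq_growth}
 \rho_0\le\rho_r\lesssim\rho_0,\qquad K_r\asymp K_t\,\eta_r/\eta_t,\qquad
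 \eta_0/\eta_t\le1+CL/K_t.
\end{equation}
If $t$ is an integer and $K_t$ exceeds a large constant, then for integers $s,k<t$ and
$r\in[k,k+1]$ the following hold.
\begin{enumerate}
\item[(i)] $\eta_{k+1}=\eta_k(1-\delta_k+O(\delta_k^2))$, \ $g_r(z_r)=(1+O(\delta_k))g_k(z_k)$, \ and
$z_{k+1}-z_k=-(1+O(\delta_k))/g_k(z_k)$.
\item[(ii)] For $|w-z_k|\le\eta_k/2$ the values of $\eta,\rho,J$ at $(w,r)$ are comparable to those
at $(z_k,k)$.
\item[(iii)] Each of the functions $g_r'(w)/g_r(w)^2$ and $\kappa/(wg_r(w))$ varies by
$O(\delta_k/J_k)$ as $r$ runs over $[k,k+1]$ and $w$ over $\{z_{r'}:k\le r'\le k+1\}$.
\item[(iv)] $\sum_{k=s}^{t-1}\delta_k\lesssim\log(\eta_s/\eta_t)$, and
$\sum_{k<t}\delta_kK_k^{-a}\lesssim K_t^{-a}$ for $a\in\{\frac12,1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq_ODE} and \eqref{eq_basic},
$$
 \frac{d}{dr}\log\eta_r=-\delta_r,\qquad \Big|\frac d{dr}\log g_r(z_r)\Big|\lesssim\delta_r,\qquad
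 0\le\frac d{dr}\log\rho_r=\frac{\kappa\eta_r}{|z_r|^2\rho_r}\lesssim\frac1L\lesssim\delta_r.
$$
This gives the first two claims in \eqref{eq_growth}. The third follows from
$\delta_r\eta_r\le1/\rho_r$.

If $K_t$ is large, then $\delta_r\le1/K_r$ is small for all $r\le t$. All the quantities then change
by factors $1+O(\delta_k)$ in unit time, which gives (i). The point $z_r$ moves by $O(\eta_k/J_k)$ in
unit time, so (ii) follows from \eqref{eq_Harnack}.

By (ii), both functions in (iii) are $O(\delta_k)$ on the disc, and so is their sum
$\partial_r\log g_r$. By Cauchy's estimate their $w$--derivatives are $O(\delta_k/\eta_k)$ on the
disc of half the radius. Their $r$--derivatives there are $\partial_w(g_r^{-1}\partial_r\log g_r)$
and $-\kappa(wg_r)^{-1}\partial_r\log g_r$, and both are $O(\delta_k/J_k)$. This proves (iii). For
(iv), compare the sums with integrals and use $\delta_r\,dr=-d\log\eta_r$ and \eqref{eq_growth}.
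\end{proof}

Put $\bar H(x,t)=\nu_t((-\infty,x))$. With principal logarithms, define on $\HH$
\begin{equation}\label{eq_Phi}
 \Phi_0=0,\qquad \Phi_{k+1}=\Phi_k+\log S_k-\int_k^{k+1}\log g_r\,dr,\qquad \Delta_k=\Phi_k'.
\end{equation}
Equations \eqref{eq_step} and \eqref{eq_ODE} show that $\Delta_k=G_k-g_k$. Since
$\Im\Phi_k(\ii\infty)=0$, it follows that
\begin{equation}\label{eq_ImPhi}
 \Im\Phi_k(x+\ii\eta)=\int\arg(x+\ii\eta-a)\,(\mu_k-\nu_k)(da)=-\pi\,P_\eta*(H-\bar H)(x,k).
\end{equation}
In the same way $\int\arg(z-a)(\nu_r-\nu_k)(da)=\int_k^r(\arg g_{r'}+\kappa\arg z)\,dr'$. Taking
boundary values gives
\begin{equation}\label{eq_Lip}
 |\bar H(x,r)-\bar H(x,k)|\le3\qquad\text{for }r\in[k,k+1]\text{ and a.e. }x.
\end{equation}
To remove the smoothing in \eqref{eq_ImPhi}, integrate the elementary bound
$$
 \Big|\pi\mathbf 1_{a\ge x}-\arg(z-a)+\eta\Re\frac1{z-a}\Big|\lesssim\frac{\eta^2}{|z-a|^2}
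$$
against $\mu_t$ and $\nu_t$. For integer $t$ the result is
\begin{equation}\label{eq_desmooth}
 \big|\pi(H-\bar H)(x,t)+\Im\Phi_t(z)\big|\lesssim K+\eta|\Delta_t(z)|.
\end{equation}
Call $x$ \emph{regular} at time $t$ if it is not an atom of $\nu_t$. For such $x$ the number $K$
increases continuously from $0$ to $n_t$ as $\eta$ runs over $(0,\infty)$.

\begin{lemma}\label{Lem_union}
Suppose that $\Pr(|H-\bar H|(x,t)>Y)\le q$ for all integers $t$ and all regular $x$. Then
$\Pr(\sup_{x,t}|H-\bar H|>Y+1)\lesssim L^2q$.
\end{lemma}

\begin{proof}
Regular points are dense, so by Fatou's lemma the hypothesis extends to both one--sided limits at
every $x$. Use these limits at the $O(L)$ integer quantiles of each $\nu_t$. Between consecutive
quantiles $H$ is monotone and $\bar H$ changes by at most $1$.
\end{proof}

\section{Concentration along characteristics}\label{Sec_conc}

This section is devoted to the following estimate. The freedom in the starting time $s$ will be used
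in Section \ref{Sec_micro}.

\begin{proposition}\label{Prop_conc}
There is a constant $C_1$ with the following property. Take a characteristic, integers $s\le t$, and
numbers $\ell\ge1+\log(\eta_s/\eta_t)$ and $\Lambda$ with $C_1\ell\le\Lambda\le K_t/C_1$. Then on
the event $\eta_s|\Delta_s(z_s)|\le\Lambda/8$,
$$
 \Pr\Big(\eta_t|\Delta_t(z_t)|>\Lambda\ \text{ or }\
 |\Im\Phi_t(z_t)-\Im\Phi_s(z_s)|>\Lambda\ \Big|\ \Sigma_s\Big)\le6e^{-c\Lambda^2/\ell}.
$$
\end{proposition}

The proof has three steps. The first two treat one transition $k\to k+1$. In them we write $z=z_k$,
$w=z_{k+1}$, drop the index $k$, and evaluate functions at $z$ unless another argument is shown. We
condition on $\Sigma_k$, and assume that $K_t$ is large and that
\begin{equation}\label{eq_good}
 y:=\eta|\Delta(z)|\le K/2.
\end{equation}
By \eqref{eq_Harnack}, we then have $|G|\asymp|g|$ and $|\Im G|\asymp\rho$ on the disc of radius
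$\eta/2$ around $z$. Put
$$
 X=\log S(w)-\log G(w),\qquad X'=\frac{S'(w)}{S(w)}-\frac{G'(w)}{G(w)},\qquad
 U=\frac{S(w)-G(w)}{G(w)}.
$$

\subsection{Step 1: The noise}

\begin{lemma}\label{Lem_noise}
We have $\|U\|_p\lesssim p\sqrt\delta$ for $p\ge1$. If $\xi$ is either $\Im X$ or $\eta_{k+1}X'$,
then for real $\vartheta$ and $0\le\lambda\le cJ$,
$$\E\exp\big(\lambda\Re(e^{\ii\vartheta}\xi)\big)\le\exp\big(C(\lambda+\lambda^2)\delta\big).$$
\end{lemma}

\begin{proof}
Let $V=\eta_{k+1}(S'-G')(w)/G(w)$ and $R=|U|+|V|$. Both $U$ and $V$ have the form
$\sum f_i(\omega_i-m_i)$ with $|f_i|\lesssim1/J$ and $\sum m_i|f_i|^2\lesssim\delta$. For real
$|f|\le\theta/2$ we have $\E e^{f(\omega_i-m_i)}\le e^{m_if^2/\theta}$. Hence
$\E e^{\lambda R}\le Ce^{C\lambda^2\delta}$ for $\lambda\le c'J$. The choice
$\lambda=c'\delta^{-1/2}=c'J/\sqrt K$ gives $\|R\|_p\lesssim p\sqrt\delta$.

Next, with $a=\eta_{k+1}G'(w)/G(w)$,
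$$X=\log(1+U),\qquad \eta_{k+1}X'=\frac{V-aU}{1+U}.$$
The zeros and poles of $S$ interlace, and $\Im S<0$ on $\HH$. In particular $-S$ maps $\HH$ to
itself, and $|S'(w)|\le|\Im S(w)|/\eta_{k+1}$. The same holds for $G$. Therefore $|a|\le1$,
$|\Im X|\le\pi$ and $|\eta_{k+1}X'|\le2$.

Considering $|U|\le\frac12$ and $|U|>\frac12$ separately, we find that $|\xi|\lesssim R$, and that
$\xi$ differs by $O(R^2)$ from the centered variable $\Im U$ or $V-aU$. Thus
$|\E\xi|\lesssim\delta$. The inequality $e^x\le1+x+x^2e^{|x|}$ and Cauchy--Schwarz now bound the
expectation in the lemma by $1+C\lambda\delta+C\lambda^2\delta e^{C\lambda^2\delta}$, which suffices.
\end{proof}

\subsection{Step 2: The drift}

Let $e(\cdot)=\int_k^{k+1}(\log g_r-\log g_k)\,dr$. Since
$\partial_r\log g_r=g_r'/g_r^2+\kappa/(zg_r)$, Lemma \ref{Lem_slow} gives
\begin{equation}\label{eq_e}
 e(w)=\frac12\Big(\frac{g'}{g^2}+\frac{\kappa}{zg}\Big)+O(\delta/K)=O(\delta),\qquad
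 e'(w)=O(\delta/\eta).
\end{equation}

\begin{lemma}\label{Lem_drift}
Let $b$ be the maximum of $\eta^2|\Delta'|$ on the segment $[z,w]$. Then $b\lesssim K$, and
\begin{align}
 \Phi_{k+1}(w)-\Phi_k(z)&=X-e(w)+O\big((y+y^2+b)\,\delta/K\big),\label{eq_dPhi}\\
 \eta_{k+1}\Delta_{k+1}(w)&=\hat Y+\eta_{k+1}X',\qquad |\hat Y|\le y+C\delta(1+y^2/K).
 \label{eq_dDelta}
\end{align}
The error term in \eqref{eq_dPhi} and the variable $\hat Y$ are $\Sigma_k$--measurable.
\end{lemma}

\begin{proof}
By \eqref{eq_Harnack}, $|\Delta'|+\eta|\Delta''|\lesssim\rho/\eta$ on the segment, so $b\lesssim K$.
Definition \eqref{eq_Phi} reads
\begin{equation}\label{eq_exact}
 \Phi_{k+1}(w)=\Phi_k(w)+\log(G/g)(w)+X-e(w).
\end{equation}
Recall that $w-z=-(1+O(\delta))/g$ and $\delta\le1/J$. Taylor's formula gives
$$\Phi_k(w)-\Phi_k(z)=-\Delta/g+O\big((y+b)/J^2\big).$$
At the point $z$ we have $\log(G/g)=\Delta/g+O(y^2/J^2)$. The derivative of $\log(G/g)$ is
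$\Delta'/G-g'\Delta/(Gg)$, so passing from $z$ to $w$ changes it by $O((y+b)/J^2)$. The terms
$\pm\Delta/g$ cancel, and $J^{-2}=\delta/K$ yields \eqref{eq_dPhi}.

Now differentiate \eqref{eq_exact} in $w$. On the segment, the derivatives of $G'/G$ and $g'/g$ are
$O(\rho/(\eta^2|g|))$. Using also \eqref{eq_e} and $\rho/(\eta^2|g|^2)=\delta/\eta$, we get
$$
 \Delta_{k+1}(w)-X'=\Delta-\frac{\Delta'}g+\frac{G'}G-\frac{g'}g+O(\delta/\eta)
 =\Big(1-\frac{G'}{Gg}\Big)\Delta+O(\delta/\eta).
$$
Here $|G'|\le(1+y/K)\rho/\eta$ and $|G|\ge(1-y/K)|g|$, so $|G'/(Gg)|\le\delta(1+4y/K)$. Multiply by
$\eta_{k+1}=\eta(1-\delta+O(\delta^2))$. The first order terms $\pm\delta y$ cancel, and
$\delta^2y\le\delta$ gives \eqref{eq_dDelta}.
\end{proof}

\subsection{Step 3: Summation over the levels}

\begin{proof}[Proof of Proposition \ref{Prop_conc}]
Let $\tau$ be the first $k\in[s,t]$ with $\eta_k|\Delta_k(z_k)|>\Lambda$, and $\tau=t$ if there is
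none. For large $C_1$, condition \eqref{eq_good} holds at all $k<\tau$. Let $Q_k$ be either
$\eta_k\Delta_k(z_k)$ or $\Im\Phi_k(z_k)-\Im\Phi_s(z_s)$. By Lemma \ref{Lem_drift}, for $k<\tau$,
$$
 Q_{k+1}=\hat Q_k+\xi_k,\qquad |\hat Q_k|\le|Q_k|+C\delta_k(1+\Lambda^2/K_k),
$$
where $\hat Q_k$ is $\Sigma_k$--measurable and $\xi_k$ is as in Lemma \ref{Lem_noise}. Consider
$$I(Q)=\frac1{2\pi}\int_0^{2\pi}\exp\big(\lambda\Re(e^{\ii\vartheta}Q)\big)\,d\vartheta .$$
This is an increasing function of $|Q|$, its logarithm is $\lambda$--Lipschitz, and
$\frac13e^{\lambda|Q|/2}\le I(Q)\le e^{\lambda|Q|}$. Applying Lemma \ref{Lem_noise} for each
$\vartheta$, we get for $k<\tau$ and $\lambda\le cK_t$
$$
 \E\big(I(Q_{k+1})\mid\Sigma_k\big)\le
 I(Q_k)\exp\big(C\lambda\delta_k(1+\Lambda^2/K_k)+C\lambda^2\delta_k\big).
$$
By Lemma \ref{Lem_slow}(iv) the exponents sum to at most
$C\lambda(\ell+\Lambda^2/K_t)+C\lambda^2\ell$. For large $C_1$ this is at most
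$\lambda\Lambda/8+C\lambda^2\ell$. Since $|Q_s|\le\Lambda/8$, Markov's inequality gives
$$\Pr(|Q_\tau|>\Lambda\mid\Sigma_s)\le3\exp(-\lambda\Lambda/4+C\lambda^2\ell).$$
Take $\lambda$ to be a small multiple of $\Lambda/\ell$. If $|Q_\tau|\le\Lambda$ for both choices of
$Q$, then $\tau=t$ and the event in the proposition does not occur.
\end{proof}

\begin{corollary}\label{Cor_rigid}
Let $\A_k=\{\sup_x|H-\bar H|(x,k)\le\Lambda_0\}$, where $\Lambda_0=C\log^2L$ with a large $C$, and let
$\A=\bigcap_k\A_k$. Then $\Pr(\A^c)\le e^{-c\log^3L}$. On $\A_k$ we have everywhere in $\HH$
\begin{equation}\label{eq_rigid}
 |\Im\Phi_k|+\eta|\Delta_k|+\eta^2|\Delta_k'|\lesssim\Lambda_0.
\end{equation}
\end{corollary}

\begin{proof}
Take $\Lambda=\log^2L$. Levels with $n_t\le C_1\Lambda$ need no argument. On the other levels, for a
regular $x$ choose $\eta$ with $K=C_1\Lambda$. Apply Proposition \ref{Prop_conc} with $s=0$, where
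$\ell\lesssim\log L$ by \eqref{eq_growth}. Then use \eqref{eq_desmooth} and Lemma \ref{Lem_union}.
The bounds \eqref{eq_rigid} follow from \eqref{eq_ImPhi} and interior estimates for harmonic
functions.
\end{proof}

\section{Coupling with the Gaussian Free Field}\label{Sec_coupling}

\subsection{Formulation}

Let $\F_t(z)$ be the integral of the GFF $\mathcal F$ against the harmonic measure of $D_t$ seen from
$\zeta_t(z)$, restricted to $\HH$; see \cite{Sh} for background. The potential of this measure is
$\G(\zeta_t(z),\cdot)-\G_{D_t}(\zeta_t(z),\cdot)$, where $\G_{D_t}$ is the Green function of $D_t$.
It is bounded, harmonic in $D_t$, and zero on $\R$. By conformal invariance, for two characteristics
$z_r,\tilde z_r$ and $t\le\tilde t$,
\begin{equation}\label{eq_covF}
 \E\,\F_t(z_t)\F_{\tilde t}(\tilde z_{\tilde t})=\G(z_0,\tilde z_0)-\G(z_t,\tilde z_t).
\end{equation}
On the diagonal this is understood by continuity. From now on $p=(\log L)^{3/2}$.

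\begin{theorem}\label{Th_coupling}
Every Dixon--Anderson chain can be coupled with $\mathcal F$ so that for all integers $t$, all
$z=x+\ii\eta\in\HH$ and all $0<\gamma\le\frac12$,
$$
 \Big\|\sqrt{\theta\pi}\,P_\eta*(H-\E H)(x,t)-\F_t(z)\Big\|_p\le C_\gamma(\log L)^CK^{-\gamma}.
$$
\end{theorem}

\subsection{White noise representation}

Let $\Gamma_k(q)$, $q\ge0$, be independent Gamma processes with mean $q$ and variance $q/\theta$. Let
$a_k(q)$ and $\bar a_r(q)$ be the quantile functions of $\mu_k$ and $\nu_r$, set to $+\infty$ when $q$
exceeds the total mass. We realize the chain by
$S_k(z)=\int(z-a_k(q))^{-1}d\Gamma_k(q)$.

We use the Koml\'os--Major--Tusn\'ady theorem \cite{KMT}. It states that a random walk $W_j$, whose
steps have mean $0$, variance $1$ and an exponential moment, can be coupled with a Brownian motion
$B$ so that $\Pr(\max_{j\le n}|W_j-B(j)|>C\log n+x)\le Ce^{-cx}$. The oscillations of $\Gamma_k$ and
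$B$ on unit intervals have exponential tails. Hence there are Brownian motions $B_k$ for which
\begin{equation}\label{eq_KMT}
 R_k=\sup_{q\le2TL}\big|\Gamma_k(q)-q-\theta^{-1/2}B_k(q)\big|\quad\text{satisfies}\quad
 \|R_k\|_p\lesssim p.
\end{equation}
Extend $B_k$ to a white noise $W$ on the strip $[k,k+1]\times\R_+$ with
$B_k(q)=W([k,k+1]\times[0,q])$, independently for different $k$. We include the first $k$ strips in
$\Sigma_k$. For the characteristic with $z_t=z$, define
\begin{equation}\label{eq_Z}
 Z_t(z)=\frac1{\sqrt\theta}\int_0^t\int_0^\infty\frac{W(dr\,dq)}{g_r(z_r)\,(z_r-\bar a_r(q))}.
\end{equation}
This is a Gaussian analytic function of $z$. We extend $Z_t$, $g_t$ and the characteristics to the
lower half--plane by conjugation, and put
$$\mathcal C_t(z_t,\tilde z_t)=\log\frac{z_0-\tilde z_0}{z_t-\tilde z_t},$$
with the branch that is continuous along the two characteristics and vanishes at $t=0$.

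\begin{lemma}\label{Lem_Z}
\begin{enumerate}
\item[(i)] For $t\le\tilde t$ we have
$\E Z_t(z_t)Z_{\tilde t}(\tilde z_{\tilde t})=\theta^{-1}\mathcal C_t(z_t,\tilde z_t)$. For integer
$s\le t$ the increment $Z_t(z_t)-Z_s(z_s)$ is independent of $\Sigma_s$, and its second absolute
moment is $\theta^{-1}\log(\eta_s/\eta_t)$.
\item[(ii)] $|\Im\mathcal C_t|\lesssim1$. Consequently
$|\partial_z\mathcal C_t(z,\tilde z)|\lesssim1/\eta$ and $\|Z_t'(z)\|_2\lesssim1/\eta$.
\item[(iii)] If $K\ge1$, then $\Var\Im Z_t(z)\le\beta^{-1}(\log L+C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq_ODE},
$$
 \int\frac{\nu_r(da)}{g_r(z_r)g_r(\tilde z_r)(z_r-a)(\tilde z_r-a)}
 =\frac{1/g_r(z_r)-1/g_r(\tilde z_r)}{z_r-\tilde z_r}=-\frac d{dr}\log(z_r-\tilde z_r),
$$
and (i) follows. With $v=\iota(z_0)$ and $\tilde v=\iota(\tilde z_0)$ we have
\begin{equation}\label{eq_ratio}
 \frac{z_t-\tilde z_t}{z_0-\tilde z_0}=\Big(\frac{z_t\tilde z_t}{z_0\tilde z_0}\Big)^{\kappa/2}\,
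 \frac{\phi_t(v)-\phi_t(\tilde v)}{v-\tilde v}.
\end{equation}
Each characteristic stays in its half--plane, and by \eqref{eq_divided} the last fraction stays in
the right half--plane. So $\Im\mathcal C_t$ is bounded. The rest of (ii) follows from interior
estimates in the two variables.

For (iii), part (i) and the M\"obius invariance of the hyperbolic metric give
$$
 2\theta\Var\Im Z_t(z)=\log\frac{\Im\zeta_t(z)}{\eta\,|\zeta_t'(z)|}
 =\log\frac{|\phi_t'(v)|\,\Im v}{\Im\phi_t(v)}.
$$
Here $|\phi_t'|\le2A_t\lesssim1$ and $\Im\phi_t(v)=\eta|z|^{-\kappa}$. By \eqref{eq_char},
$|v-\phi_t(v)|=t|z|^{-\kappa}/|g_t(z)|$. Thus $\Im v/\Im\phi_t(v)\le1+t/J\lesssim L$.
\end{proof}

Use $\Im a\Im b=\frac12\Re(a\bar b-ab)$ in Lemma \ref{Lem_Z}(i). It shows that the family
$-\sqrt{\theta/\pi}\,\Im Z_t(z)$ has covariance \eqref{eq_covF}, so it has the law of $\F_t(z)$.
Sampling $\mathcal F$ from its conditional law given these averages, we may and do assume that
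\begin{equation}\label{eq_ident}
 \F_t(z)=-\sqrt{\theta/\pi}\,\Im Z_t(z)\qquad\text{for all integers $t$ and all $z\in\HH$.}
\end{equation}
This is our coupling.

\subsection{Proof of Theorem \ref{Th_coupling}}

The mean of $\Im\Phi_t$ is described by
$$
 \mathfrak m_t(z)=\Im\int_0^t\Big(\frac{1-\theta}{2\theta}\,\frac{g_r'}{g_r^2}(z_r)
 -\frac{\kappa}{2z_rg_r(z_r)}\Big)dr
 =\frac{\theta-1}{2\theta}\Im\mathcal C_t(z,z)+\frac\kappa2\big(\arg z-\arg\zeta_t(z)\big).
$$
The second expression comes from \eqref{eq_ODE}. By Lemma \ref{Lem_Z}(ii), $\mathfrak m_t$ is a
harmonic function bounded by a constant. In view of \eqref{eq_ImPhi} and \eqref{eq_ident}, Theorem
\ref{Th_coupling} follows from the next statement after subtracting expectations.

\begin{proposition}\label{Prop_error}
For integer $t$ the harmonic function $E_t=\Im\Phi_t-\mathfrak m_t-\Im Z_t$ satisfies
$\|E_t(z)\|_p\le C_\gamma(\log L)^CK^{-\gamma}$ for all $0<\gamma\le\frac12$.
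\end{proposition}

\begin{proof}
We always have $|\Im\Phi_t|\lesssim L$. By Lemma \ref{Lem_Z}(i) and \eqref{eq_growth},
$\|Z_t(z)\|_{2p}\lesssim\sqrt{p\log(2+L/K)}$. Also $\Pr(\A^c)^{1/2p}\le e^{-c(\log L)^{3/2}}$ and
$K\lesssim L$. So the event $\A^c$ can be ignored. If $K\le\log^3L$, the claim follows from these
bounds and \eqref{eq_rigid}.

Let $K>\log^3L$; it suffices to take $\gamma=\frac12$. Follow the characteristic with $z_t=z$, and
attach the index $k$ to the objects of Section \ref{Sec_conc}. On $\A_k$ condition \eqref{eq_good}
holds and $y,b\lesssim\Lambda_0$. Summing \eqref{eq_dPhi} with Lemma \ref{Lem_slow}(iv), we get on
$\A$
\begin{equation}\label{eq_sum}
 \Im\Phi_t(z)=\sum_{k<t}\Im\big(X_k-e_k(z_{k+1})\big)+O(\Lambda_0^2/K).
\end{equation}
Since $|\Im X_k|\le\pi$, the expansion $\Im X_k=\Im U_k-\frac12\Im U_k^2+O(|U_k|^3)$ holds for all
values of $U_k$. By Lemma \ref{Lem_noise} the cubic terms contribute to the $L^p$ norm at most
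$$Cp^3\sum_k\delta_k^{3/2}\le Cp^3\sum_k\delta_kK_k^{-1/2}\lesssim p^3K^{-1/2}.$$
On $\A_k$, by \eqref{eq_rigid} and Lemma \ref{Lem_slow}(iii),
$$
 \E(U_k^2\mid\Sigma_k)=-\frac{G_k'}{\theta G_k^2}(z_{k+1})
 =-\frac{g_k'}{\theta g_k^2}(z_k)+O(\Lambda_0\delta_k/K_k).
$$
Combine this with \eqref{eq_e}. The terms $-\frac12\Im\E(U_k^2\mid\Sigma_k)-\Im e_k(z_{k+1})$ form a
Riemann sum for $\mathfrak m_t(z)$, and by Lemma \ref{Lem_slow}(iii),(iv) the error is
$O(\Lambda_0/K)$.

It remains to bound the sums over $k$ of the martingale differences
$$
 d_k=\mathbf 1_{\A_k}\big(U_k^2-\E(U_k^2\mid\Sigma_k)\big),\qquad
 \tilde d_k=\mathbf 1_{\A_k}\big(U_k-Z_{k+1}(z_{k+1})+Z_k(z_k)\big).
$$
We claim that
\begin{equation}\label{eq_claim}
 \|d_k\|_p+\|\tilde d_k\|_p\le(\log L)^C\sqrt{\delta_k/K_k}.
\end{equation}
Burkholder's inequality $\|\sum d_k\|_p\lesssim p(\sum\|d_k\|_p^2)^{1/2}$ and Lemma
\ref{Lem_slow}(iv) then finish the proof.

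For $d_k$ the claim follows from Lemma \ref{Lem_noise} and $\delta_k\le1/K_k$. For $\tilde d_k$ we
work on $\A_k$ and put
$$
 f(q)=\frac1{G_k(z_{k+1})(z_{k+1}-a_k(q))},\qquad f_r(q)=\frac1{g_r(z_r)(z_r-\bar a_r(q))}.
$$
Then
$$
 \tilde d_k=\int f\,d\big(\Gamma_k(q)-q-\theta^{-1/2}B_k(q)\big)
 +\theta^{-1/2}\int_k^{k+1}\!\!\int(f-f_r)\,W(dr\,dq).
$$
Since $a_k$ is monotone, the supremum and the total variation of $f$ are $O(1/J_k)$. Summing by
parts, the first integral is $O(R_k/J_k)$. As $J_k^{-1}=\sqrt{\delta_k/K_k}$, it obeys
\eqref{eq_claim} by \eqref{eq_KMT}.

Given $\Sigma_k$, the second integral is Gaussian. It is enough to show that
$\int|f-f_r|^2dq\lesssim\Lambda_0^2\delta_k/K_k$. Write $\psi(a)=1/(z_r-a)$. By Lemma \ref{Lem_slow}
and \eqref{eq_rigid},
$$\psi(a_k(q))/g_r(z_r)=(1+O(\Lambda_0/J_k))f(q).$$
Since $\int|f|^2dq\lesssim\delta_k$, this replacement costs $O(\Lambda_0^2\delta_k/J_k^2)$. Finally,
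by \eqref{eq_Lip},
$$
 \int|\psi(a_k(q))-\psi(\bar a_r(q))|^2dq\le\frac2{\eta_r}\int|\psi'(x)|\,
 |H(x,k)-\bar H(x,r)|\,dx\lesssim\frac{\Lambda_0}{\eta_r^2}.
$$
Division by $|g_r(z_r)|^2$ gives $O(\Lambda_0/J_k^2)=O(\Lambda_0\delta_k/K_k)$, as required.
\end{proof}

\section{The microscopic scale}\label{Sec_micro}

Here we remove the smoothing from Theorem \ref{Th_coupling} and prove the following bound. Throughout,
$\ell_*=\log\log L$.

\begin{theorem}\label{Th_upper}
For every Dixon--Anderson chain, with probability at least $1-C/\log L$,
$$\sup_{x,t}|H(x,t)-\E H(x,t)|\le\frac2{\pi\sqrt\beta}\log L+C\ell_*.$$
\end{theorem}

The key is a comparison of $H$ with $Z$ whose failure stays unlikely even when $Z$ is very large.

\begin{proposition}\label{Prop_micro}
There is a constant $C_2$ with the following property. Let $t$ be an integer and let $z=x+\ii\eta$
satisfy $C_2\ell_*\le K\le\log L$. There is an event $\Ev(z)$ such that
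\begin{equation}\label{eq_micro}
 \big|\pi(H-\bar H)(x,t)+\Im Z_t(z)\big|\lesssim K
\end{equation}
outside $\Ev(z)$ and another event of probability at most $e^{-p}$. Moreover, for
$\tilde z=x+\ii\tilde\eta$ with $\tilde\eta\ge\eta$ and for $|\lambda|\le2\sqrt\beta$,
\begin{equation}\label{eq_tilt}
 \E\big(\mathbf 1_{\Ev(z)}e^{\lambda\Im Z_t(\tilde z)}\big)\le
 e^{-cK^2/\ell_*}\,\E e^{\lambda\Im Z_t(\tilde z)}.
\end{equation}
The constant $c$ does not depend on $C_2$, which may be increased.
\end{proposition}

\begin{proof}
Let $K^*$ be a fixed large power of $\log L$. Follow the characteristic with $z_t=z$. Let $s$ be the
largest integer in $[0,t]$ with $K_s\ge K^*$, and $s=0$ if there is none. By Lemma \ref{Lem_slow} we
have $K_s\lesssim K^*$, so $1+\log(\eta_s/\eta_t)\le\ell:=C\ell_*$. Put $\Lambda=K/C_1$. For large
$C_2$, Proposition \ref{Prop_conc} applies with these $\ell$ and $\Lambda$.

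The quantity $|E_s(z_s)|+\eta_s|\nabla E_s(z_s)|$ is at most a constant times the average of $|E_s|$
over the circle of radius $\eta_s/2$ around $z_s$. If $s=0$ it vanishes. Otherwise its $L^p$ norm is
$O(1)$ by Proposition \ref{Prop_error} and the choice of $K^*$. Recall that $\mathfrak m_s$ is bounded
and harmonic, and that $|\Delta_s|=|\nabla\Im\Phi_s|$. So outside an event of probability $e^{-p}$,
\begin{equation}\label{eq_restart}
 |\Im\Phi_s(z_s)-\Im Z_s(z_s)|\le C,\qquad \eta_s|\Delta_s(z_s)|\le\eta_s|Z_s'(z_s)|+C.
\end{equation}
Let $\Ev(z)=\Ev_1\cup\Ev_2\cup\Ev_3$, where
$$\Ev_1=\{\eta_s|Z_s'(z_s)|>\Lambda/16\},\qquad \Ev_2=\{|Z_t(z)-Z_s(z_s)|>\Lambda\},$$
and $\Ev_3$ is the intersection of $\{\eta_s|\Delta_s(z_s)|\le\Lambda/8\}$ with the event estimated in
Proposition \ref{Prop_conc}. If \eqref{eq_restart} holds and $\Ev(z)$ does not occur, then
$\eta|\Delta_t(z)|\le\Lambda$ and $|\Im\Phi_t(z)-\Im Z_t(z)|\lesssim\Lambda$. Now \eqref{eq_desmooth}
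gives \eqref{eq_micro}.

Let $\mathbb Q$ be the probability measure with density proportional to
$e^{\lambda\Im Z_t(\tilde z)}$. Under $\mathbb Q$ the variable $\eta_sZ_s'(z_s)$ is Gaussian with
unchanged covariance and with mean $\lambda\eta_s\E\big(Z_s'(z_s)\Im Z_t(\tilde z)\big)$. Both are
$O(1)$ by Lemma \ref{Lem_Z}(i),(ii). Hence $\mathbb Q(\Ev_1)\lesssim e^{-cK^2}$.

By Lemma \ref{Lem_Z}(i) and Proposition \ref{Prop_conc},
$\Pr(\Ev_2\cup\Ev_3\mid\Sigma_s)\lesssim e^{-cK^2/\ell_*}$. Write
$\Im Z_t(\tilde z)=\Im Z_s(\tilde z_s)+N$, where $N$ is Gaussian and independent of $\Sigma_s$. The
map $z\mapsto z_s$ sends $\HH$ holomorphically to $\HH$. By the Herglotz representation,
$\Im z_s/\Im z$ does not increase along vertical lines. Therefore $\Var N\le\ell/\theta$. The
conditional Cauchy--Schwarz inequality gives
$$
 \mathbb Q(\Ev_2\cup\Ev_3)\lesssim e^{-cK^2/(2\ell_*)}\,
 \frac{(\E e^{2\lambda N})^{1/2}}{\E e^{\lambda N}}\le e^{-cK^2/(2\ell_*)+C\ell_*}.
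$$
Since $K\ge C_2\ell_*$, this proves \eqref{eq_tilt} for large $C_2$.
\end{proof}

\begin{corollary}\label{Cor_L2}
If $K=C_2\ell_*$, then $\|\pi(H-\bar H)(x,t)+\Im Z_t(z)\|_2\lesssim\ell_*$. Moreover,
$|\E H-\bar H|\lesssim\ell_*$ for all $x$ and all integers $t$.
\end{corollary}

\begin{proof}
The variable in question has $L^4$ norm $O(\log^2L)$ by Corollary \ref{Cor_rigid} and Lemma
\ref{Lem_Z}(iii). For large $C_2$, \eqref{eq_tilt} with $\lambda=0$ gives
$\Pr(\Ev(z))\le(\log L)^{-8}$. So the first claim follows from \eqref{eq_micro} and Cauchy--Schwarz.
Taking expectations gives the second claim at regular $x$, and left continuity extends it to all
$x$. Levels with $n_t\le C_2\ell_*$ are trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th_upper}]
By Corollary \ref{Cor_L2} we may center by $\bar H$. We may also assume that $n_t>2(\log L)^{2/3}$.
Fix a regular $x$. Let $z^j$ be the point above $x$ at which $K$ equals $K^j=2^jC_2\ell_*$. Here
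$0\le j\le j_*$, and $j_*$ is the first index with $K^j\ge(\log L)^{2/3}$.

By Proposition \ref{Prop_micro}, outside an event of probability $L^{-3}$ the event $\Ev(z^{j_*})$
does not occur, and neither does any of the additional exceptional events. Let $j$ be the first index
for which $\Ev(z^j)$ does not occur. Then
$$\pi|H-\bar H|(x,t)\le|\Im Z_t(z^j)|+CK^j,$$
and $\Ev(z^{j-1})$ occurs if $j\ge1$.

Take $\lambda=2\sqrt\beta$. By Lemma \ref{Lem_Z}(iii), $\E e^{\pm\lambda\Im Z_t(z^j)}\lesssim L^2$.
Put $Y=2\beta^{-1/2}\log L+C_3\ell_*$. Markov's inequality and \eqref{eq_tilt}, applied with
$z=z^{j-1}$ and $\tilde z=z^j$, give
$$
 \Pr\big(\pi|H-\bar H|(x,t)>Y\big)\lesssim L^{-3}+L^2e^{-\lambda Y}
 \Big(e^{CK^0}+\sum_{j=1}^{j_*}e^{CK^j-c(K^{j-1})^2/\ell_*}\Big).
$$
The bracket has $O(\ell_*)$ terms, each at most $e^{C\ell_*}$, while
$e^{-\lambda Y}=L^{-4}e^{-\lambda C_3\ell_*}$. For large $C_3$ the probability is therefore
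$O(L^{-2}/\log L)$. Lemma \ref{Lem_union} completes the proof.
\end{proof}

\section{The Jacobi case}\label{Sec_Jacobi}

We now take $\kappa=2$ and $\mu_0=\alpha\delta_0+M\delta_1$, and prove the results of the
introduction. Constants may depend on $\hat\alpha$, $\hat M$, $\B$, $\sigma$ and $\gamma$.

\subsection{Identification of the field}

Put $u=\zeta G_0(\zeta)=\alpha+M\zeta/(\zeta-1)$, so that $\zeta=(u-\alpha)/(u-\alpha-M)$. Then
\eqref{eq_char} becomes
$$
 z_t=\frac{u}{u+t}\cdot\frac{u-\alpha}{u-\alpha-M},\qquad g_t(z_t)=\frac{(u+t)^2}{\zeta u},
$$
and the first equation is \eqref{eq_Omega}. The map $\zeta\mapsto\bar u$ is an anticonformal
automorphism of $\HH$. It preserves the law of the GFF, and we use it to transport the field of
Section \ref{Sec_coupling}. It sends the boundary value $\zeta_t(x+\ii0)$ to $\Omega(x,t)$ when the
latter is defined, and to a point of $\R\cup\{\infty\}$ otherwise. Harmonic measure is the image of
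the Poisson kernel under $\zeta_t$. Hence $\F_t(x+\ii\eta)=(P_\eta*\f_t)(x)$, and Theorem
\ref{Th_coupling} reads
\begin{equation}\label{eq_Jac}
 \big\|P_\eta*(\h_t-\f_t)(x)\big\|_p\le C_\gamma(\log L)^CK^{-\gamma},\qquad0<\gamma\le\tfrac12.
\end{equation}

\begin{lemma}\label{Lem_bulk}
Let $(x,t/L)$ and $(\tilde x,\tilde t/L)$ lie in $\B$, and let $0<\eta\le1$. Then $K\asymp L\eta$ at
$(x+\ii\eta,t)$, and
\begin{equation}\label{eq_logcov}
 2\pi\,\E\,\F_t(x+\ii\eta)\F_{\tilde t}(\tilde x+\ii\eta)
 =-\log\big(\eta+|x-\tilde x|+|t-\tilde t|/L\big)+O(1).
\end{equation}
\end{lemma}

\begin{proof}
The point $\zeta_t(x+\ii\eta)$ is the unique root in $\HH$ of a quadratic equation, also at $\eta=0$.
It depends continuously on $x,\eta,\alpha/L,M/L,t/L$, and so it stays in a fixed compact subset of
$\HH$. The formula for $g_r(z_r)$ then gives $|g_r(z_r)|\asymp L$ for $r\le t$. Also
$\rho_r\ge\rho_0\gtrsim L$. Thus $\rho_r\asymp L$ and $K\asymp L\eta$. By \eqref{eq_ODE}, both the
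speed of the characteristic and the rate of decrease of its imaginary part are of order $1/L$.

Let $t\le\tilde t$, $z_t=x+\ii\eta$ and $\tilde z_{\tilde t}=\tilde x+\ii\eta$. By \eqref{eq_covF} the
left side of \eqref{eq_logcov} equals
$$
 \log|z_0-\overline{\tilde z_0}|+\log\Big|\frac{z_t-\tilde z_t}{z_0-\tilde z_0}\Big|
 -\log|z_t-\overline{\tilde z_t}|.
$$
The first term is bounded. For the second use \eqref{eq_ratio}. Here $\phi_t$ has one pole, so its
divided difference is $A_t-tc_1/((v-v_1)(\tilde v-v_1))$. This never vanishes for
$v,\tilde v\in\HH$, so the second term is bounded by compactness. Finally, the bounds on the speed
give $|z_t-\overline{\tilde z_t}|\asymp\eta+|x-\tilde x|+|t-\tilde t|/L$.
\end{proof}

\subsection{Proof of Theorem \ref{Th_main}}

Write $d=\h_k-\f_k$ and $\Psi(y+\ii\eta)=(P_\eta*d)(y)$.

(a) The atom of $\nu_k$ at $0$ gives $K\gtrsim L\eta^2/|z|^2$. By \eqref{eq_Jac},
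\begin{equation}\label{eq_Psi}
 \|\Psi(z)\|_p\lesssim(\log L)^CL^{-\gamma}(|z|/\eta)^{2\gamma}.
\end{equation}
Since $d$ is supported in $[0,1]$, the odd reflection of $\Psi$ is harmonic off $[0,1]$ and vanishes
at infinity. Poisson's formula for the exterior of a disc gives
$|\Psi(z)|\lesssim|z|^{-1}\int_{|w|=2}|\Psi(w)|\,|dw|$ for $|z|\ge3$. As $2\gamma<1$, \eqref{eq_Psi}
is integrable over this circle. Hence $\|\Psi(z)\|_p\lesssim(\log L)^CL^{-\gamma}/|z|$ for
$|z|\ge3$. By Plancherel's theorem,
$$\|d\|_{H^{-\sigma}}^2\asymp\int_0^1\int_\R\eta^{2\sigma-1}|\Psi(y+\ii\eta)|^2\,dy\,d\eta.$$
Since $4\gamma<2\sigma$, Minkowski's inequality bounds the $L^p$ norm of $\|d\|_{H^{-\sigma}}$ by
$C(\log L)^CL^{-\gamma}$. The maximum over $k$ costs a factor $(TL+1)^{1/p}=O(1)$. Running the
argument with a slightly larger $\gamma$ absorbs the logarithms.

(b) Fix a smooth function $\chi$ supported in $[-1,1]$ and equal to $1$ near $0$. Put
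$$\psi(y,\eta)=\eta\,\chi(\eta/\eps)\,\eps^{-1}\varphi((y-x)/\eps).$$
On the real line $\psi$ vanishes and $\partial_\eta\psi$ is the test function. By Green's formula the
pairing in (b) equals $-\iint_\HH\Psi\,\nabla^2\psi$. (Apply the formula to $\Psi(\cdot+\ii\eta_0)$
and let $\eta_0\to0$.) The Laplacian $\nabla^2\psi$ is $O(\eps^{-2})$ and is supported in
$[x-\eps,x+\eps]\times[0,\eps]$. There $\|\Psi\|_p\lesssim(\log L)^C(L\eta)^{-1/2}$ by \eqref{eq_Jac}
and Lemma \ref{Lem_bulk}. Integration gives the claim.

(c) By Lemma \ref{Lem_bulk}, $K=C_2\ell_*$ at some height $\eta\asymp\ell_*/L$. Corollary
\ref{Cor_L2} and \eqref{eq_ident} give $\|\h_k(x)-\F_k(x+\ii\eta)\|_2\lesssim\ell_*$. Integrating the
bound on $Z_k'$ from Lemma \ref{Lem_Z}(ii) along the vertical segment, we get
$\|\F_k(x+\ii\eta)-\F_k(x+\ii/L)\|_2\lesssim\log\ell_*$. \qed

\medskip
Corollary \ref{Cor_CLT} follows from part (c) and \eqref{eq_logcov} with $\eta=1/L$.

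\subsection{Proof of Theorem \ref{Th_max}}

The upper bound is Theorem \ref{Th_upper}. For the lower bound we use the following case of
Ding--Roy--Zeitouni \cite[Theorem 1.2]{DRZ}. Suppose that a centered Gaussian field on
$\{0,\dots,N-1\}^2$ has covariance $\log N-\log\max(1,|a-b|)+O(1)$, uniformly in the sites $a,b$ and
in $N$. Then its maximum minus $2\log N-\frac34\log\log N$ is tight.

Let $\B$ be a closed square in $\mathcal D\cap\{\hat N\le T\}$. Put
$\eta=\lceil(\log L)^{C_4}\rceil/L$ with a large constant $C_4$. Take an $N\times N$ grid of points
$(x,k/L)\in\B$ with integer $k$, mesh $\eta$ and $N\asymp1/\eta$. By \eqref{eq_logcov}, the cited
theorem applies to $\pm\sqrt{2\pi}\,\F_k(x+\ii\eta)$ on this grid. So with probability tending to $1$
its maximum is at least $2\log L-C\ell_*$.

By \eqref{eq_Jac} and $N^{2/p}=O(1)$, the maximum of $|P_\eta*(\h_k-\f_k)(x)|$ over the grid has
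$L^p$ norm $O(1)$. A Poisson average does not exceed the supremum of the function. Hence, with
probability tending to $1$,
$$
 \max_{k\le TL}\sup_x\pm\h_k(x)\ge\frac{2\log L}{\sqrt{2\pi}}-C\ell_*.
$$
Dividing by $\sqrt{\theta\pi}$ and using $2\theta=\beta$ gives the lower bound. \qed

\end{document}
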